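\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Perv}{\operatorname{Perv}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\FF}{\mathbf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fE}{\mathfrak E}
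\def\D{\Delta}
\def\N{\nabla}
\def\Th{\Theta}
\def\f{\varphi}
\def\la{\lambda}
\def\i{^{-1}}
\def\bu{^\bullet}

\begin{document}

\title{Koszul duality between partial flag varieties and $G$-zips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Lusztig's stratification of a partial flag variety and the Ekedahl--Oort stratification are Koszul dual. More precisely, their categories of unipotent perverse sheaves are module categories over a pair of dual Koszul algebras. In particular, their matrices of local intersection cohomology are inverse to each other, up to signs and transposition.
\end{abstract}
\maketitle

\section*{Introduction}

A reductive group $G$ over a finite field, together with a class of parabolic subgroups, gives rise to two stratifications. One is Lusztig's partition of the partial flag variety into fine Deligne--Lusztig varieties \cite{L1}, whose closure relation was found by He \cite{H}. The other is the stratification of the stack of $G$-zips \cite{PWZ1, PWZ2}, which governs the Ekedahl--Oort strata of Shimura varieties. They are attached to the Hodge--Tate and the de Rham period map respectively, and Andreatta \cite{A} compared them set-theoretically. For Borel subgroups, both have the singularities of Schubert varieties. One then has the inversion formula of Kazhdan and Lusztig \cite{KL}, which is explained by the Koszul self-duality of category $\cO$ \cite{S1, BGS}.

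We show that for every $G$, every parabolic subgroup and every $q$, the two stratifications are Koszul dual (Theorem \ref{main}). On each side the perverse sheaves built from unipotent local systems form a highest weight category, and this category is Koszul. The Ext algebra of the intersection complexes on either side is the endomorphism algebra of the projective objects on the other. Consequently the polynomials $p_{\la,\nu}$ recording the stalks of intersection complexes satisfy
$$\sum_\nu p_{\la,\nu}(t)\,p_{\mu^\vee,\nu^\vee}(-t)=\delta_{\la,\mu},$$
where the first factor comes from fine Deligne--Lusztig varieties and the second from Ekedahl--Oort strata. The stalks on one side also give the Loewy series of the extensions by zero on the other (Corollary \ref{inv}). Constant sheaves are paired with Steinberg local systems, so constant coefficients alone do not reveal the duality. We work with $\overline{\mathbf Q}_\ell$-coefficients and do not treat non-unipotent local systems.

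The simple objects were studied in \cite{L1} and, for $G$-zips, in \cite{La}. Our proof identifies both algebras with one partial trace of the category of Soergel bimodules. It uses the two realizations of that category due to Soergel and to Bezrukavnikov and Yun \cite{BY}, on which Frobenius acts by inverse scalars. The idea of taking traces of Hecke categories comes from \cite{BN}; for the Frobenius-twisted case see \cite{L2, E1, Zhu, GRV}. Partial traces were related to parabolic character sheaves in \cite{LNY}. We need an additive form of these results and prove it directly in section 3.

\section{The pieces}

\subsection{}\label{not} Let $G$ be a connected reductive group over an algebraic closure of $\FF_q$. Fix a Borel subgroup $B=TU$. Let $W$ be the Weyl group, $l$ its length function and $I$ the set of simple roots. We use one letter for a simple root and its reflection. For $J\subset I$ we have the standard parabolic subgroup $P_J=L_JU_J$, the group $B_J=B\cap L_J$, the longest element $w_J$ of $W_J$, and the set ${}^JW$ of minimal representatives of $W_J\backslash W$. Deodhar's lemma states:

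(a) if $y\in{}^JW$ and $s\in I$, then either $ys\in{}^JW$ or the root $y(s)$ lies in $J$.

We pass to perfections, so that Frobenius maps become invertible. This does not affect \'etale sheaves. Let $E=\overline{\mathbf Q}_\ell$ with $\ell\nmid q$. We write $D(-)$ for the bounded constructible derived category with coefficients in $E$, and ignore Tate twists. Put $\Hom\bu(M,N)=\prod_i\Hom(M,N[i])$, $V=X_*(T)\otimes E$ and $r=\dim T$.

\subsection{}\label{data} A {\it datum} is a pair $d=(J,\f)$ of the following kind. The map $\f$ is a Frobenius map of $G$ for some $\FF_q$-structure, or the inverse of one, and $\f(T)=T$. Thus $\f$ acts on $V$ as $c\psi$, where $c=q^{\pm1}$ and $\psi$ is an automorphism of finite order of the root datum. The subset $J\subset I$ is such that $J'=\psi(J)$ is contained in $I$. The group
$$R_d=\{(ha,\f(h)a');\ h\in L_J,\ a\in U_J,\ a'\in U_{J'}\}$$
acts on $G$ by left and right translation. Set $\cZ=\cZ_d=[G/R_d]$.

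Let $u=w_Iw_J$. A {\it dual} of $d$ is a datum $d^\vee=(u(J),\f^\vee)$ such that $\f^\vee$ acts on $V$ as $c\i\psi u\i$. It exists by the isogeny theorem. Since $w_Iw_{u(J)}=u\i$, the datum $d$ is a dual of $d^\vee$.

For $y\in{}^JW$, let $K=K(y)$ be the largest subset of $J$ with $y\psi(K)=K$. Then $\sigma_y=\Ad(\dot y)\circ\f$ preserves $L_K$ and $B_K$. Let $\Gamma_y$ be the finite reductive group $L_K^{\sigma_y}$. Let $\cO_y$ be the $R_d$-orbit of $\dot y$ and $j_y:\cZ_y\to\cZ$ the corresponding substack, which we call a {\it piece}. The map $y\mapsto uy$ is a bijection ${}^JW\to{}^{u(J)}W$, we have $l(uy)=l(u)-l(y)$, and the subset attached to $uy$ by $d^\vee$ is $u(K(y))$.

The next lemma is essentially contained in \cite{H} and \cite{PWZ1}.

\begin{lem}\label{orb}
(1) $G=\sqcup_{y\in{}^JW}\cO_y$. Moreover $P_K\dot yB\subset\cO_y$ and $\dim\cO_y=\dim P_J+l(y)$.

(2) For $h\in L_J$, we have $h\i\dot y\f(h)\in P_K\dot yB$ if and only if $h\in P_K$. The stabilizer of $\dot y$ in $R_d$ is an extension of $\Gamma_y$ by a unipotent group.

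(3) The boundary of $P_K\dot yB$ meets only orbits $\cO_{y'}$ with $l(y')<l(y)$.
\end{lem}

\begin{proof}
If $c=q$, then by \cite[Theorems 1.3 and 1.5]{PWZ1} there are $|{}^JW|$ orbits and $B\dot yB\subset\cO_y$. Let $c=q\i$. Inversion in $G$ replaces $d$ by $(J',\f\i)$, so the number of orbits is the same. Before perfection, the group $\{(\f\i(b)a,ba');\ b\in B_{J'}, a\in U_J, a'\in U_{J'}\}$ has the same Lie algebra as $U_J\times B$. The latter acts transitively and separably on $B\dot yB$. So all orbits of the former on $B\dot yB$ are open, and again $B\dot yB\subset\cO_y$.

We have $P_K\dot yB=U_KL_K\dot yU_{\psi(K)}$, and the component in $L_K$ is well defined. By Lang's theorem for $\sigma_y$, each element of this set is $\f$-conjugate under $L_K$ to an element of $B\dot yB$. Hence $P_K\dot yB\subset\cO_y$.

Suppose that $y,y'\in{}^JW$, $l(y')\ge l(y)$, $v\in W_J$, $h\in B_J\dot vB_J$ and $h\i\dot y\f(h)\in B\dot y'B$. Then $Bvy'B$ meets $ByB\psi(v)B$, so $vy'=yx$ with $x\le\psi(v)$. Comparing lengths, we get $l(y')=l(y)$, $x=\psi(v)$ and $l(yx)=l(y)+l(x)$. Let $v=s_1\cdots s_m$ be reduced. The minimal representatives of the cosets $W_Jy\psi(s_1\cdots s_i)$ increase weakly from $y$ to $y'$, so they all equal $y$. Thus $y'=y$. By \ref{not} (a), each root $s_i'=y\psi(s_i)$ lies in $J$, and $v=s_1'\cdots s_m'$. So the support of $v$ is stable under $y\psi$, and $v\in W_K$.

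This proves that the $\cO_y$ are distinct, hence exhaust $G$. Together with the preceding paragraph it proves the first assertion of (2). The second follows by taking components in $L_K$.

Finally, $P_K\dot yB$ and its boundary are stable under the subgroup of $R_d$ given by $h\in P_K$, which has codimension $\dim P_J/P_K$. By (2), $\dim\cO_y=\dim P_K\dot yB+\dim P_J/P_K=\dim P_J+l(y)$. The $R_d$-saturation of the boundary has smaller dimension. This gives (3).
\end{proof}

\subsection{} By Lemma \ref{orb} (2), the category $D(\cZ_y)$ is semisimple, and each representation of $\Gamma_y$ defines a local system on $\cZ_y$. We normalize the perverse $t$-structure so that local systems on $\cZ_y$ placed in degree $-l(y)$ are perverse.

Let $\Lambda_d$ be the set of pairs $\la=(y,\chi)$, where $y\in{}^JW$ and $\chi$ is an irreducible unipotent representation of $\Gamma_y$. Set
$$\D(\la)=j_{y!}\chi[l(y)],\qquad \N(\la)=j_{y*}\chi[l(y)],\qquad \IC(\la)=j_{y!*}\chi[l(y)].$$
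Let $\Perv_d$ be the category of perverse sheaves on $\cZ_d$ whose composition factors are among the $\IC(\la)$. For $\mu=(y',\chi')$ put
$$p_{\mu,\la}(t)=\sum_i\dim\Hom(\IC(\la),\N(\mu)[i])\,t^i.$$
The coefficient of $t^i$ is the multiplicity of $\chi'$ in the stalk of $\IC(\la)$ at $\dot y'$ in degree $-l(y')-i$.

\subsection{}\label{ex} Here is the main example. Let $F$ be a Frobenius map preserving $B$ and $T$ and acting on $V$ as $q\delta$. Let $d=(J,F)$ and $\cP_J=G/P_J$. Then $R_d$ is the group of \cite[3.1]{H}. The Lang map gives a morphism $[G^F\backslash\cP_J]\to\cZ_d$, which is a bundle of affine spaces. The preimage of $\cZ_y$ is Lusztig's stratum $\cP_{J,y}$; see \cite[3.2]{H}. So $\Perv_d$ is the category of $G^F$-equivariant perverse sheaves on $\cP_J$ whose composition factors are intersection complexes of unipotent local systems on the $\cP_{J,y}$.

Let $F'$ be a Frobenius map preserving $B$ and $T$ and acting on $V$ as $q\delta\i$. If $\delta^2=1$, we may take $F'=F$. Then $\f^\vee=(F')\i\circ\Ad(\dot u)\i$ defines a dual of $d$. Let $P_J^-$ be the parabolic subgroup opposite to $P_J$. The map $g\mapsto g\i\dot u$ identifies $\cZ_{d^\vee}$ with the quotient of $G$ by
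$$\{(a,b)\in P_{\delta(J)}\times P_J^-;\ F'(\bar a)=\bar b\},$$
where the bars denote Levi components. By \cite{PWZ2}, this is the stack of $G$-zips for $(G,F')$ and a cocharacter with parabolic subgroup $P_{\delta(J)}$. Every stack of $G$-zips with $G$ connected reductive arises in this way.

\section{Hecke categories}

\subsection{}\label{hecke} We treat two monoidal triangulated categories $\cH$ at the same time. Convolution is written as juxtaposition.

{\it Case (e).} $\cH=D([B\backslash G/B])$. The objects $\D_w$ and $\N_w$ are the $!$- and $*$-extensions of the constant sheaf on $BwB$, without shift. For $s\in I$, $\Th_s$ is the constant sheaf on $\overline{BsB}$. Put $\Sigma=2\mathbf Z$.

{\it Case (m).} $\cH$ is the completed category of unipotently monodromic complexes on $[U\backslash G/U]$ from \cite{BY}. Its objects are pro-objects, to which sheaf operations are applied termwise. Here $\D_w$, $\N_w$ and $\Th_s$ are the free-monodromic standard, costandard and tilting perverse sheaves. Put $\Sigma=\{0\}$.

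We suppress shifts by elements of $\Sigma$. The unit object is $\one=\D_1$. The ring $A=\Hom\bu(\one,\one)$ is the completed symmetric algebra of $V^*$ in case (e), and of $V$ in case (m). We identify $V^*$ with $V$ by a form invariant under $W$ and $\psi$. Every $\Hom\bu(M,N)$ is an $A$-bimodule. For $x\in W$, let $A_x$ be $A$ with the right action twisted by $x$. Let $\cS$ be the category of all products $\Th_{s_1}\cdots\Th_{s_m}$, with morphisms $\Hom\bu$. We use the following facts; see \cite[sections 3, 4 and appendices A, C]{BY}.

(a) $\D_x\D_{x'}\cong\D_{xx'}$ and $\N_x\N_{x'}\cong\N_{xx'}$ if $l(xx')=l(x)+l(x')$. The object $\D_x$ is invertible, with inverse $\N_{x\i}$.

(b) $\Hom\bu(\D_x,\N_{x'})=0$ for $x\ne x'$. For $x=x'$ it is $A_x$, and it lives in degrees in $\Sigma$.

(c) There are distinguished triangles $\D_s\to\Th_s\to\one$ and $\one\to\Th_s\to\N_s$.

(d) $\cS$ is monoidally equivalent, compatibly with the actions of $A$, to the category of tensor products of the bimodules $A\otimes_{A^s}A$.

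By (d), each $X\in\cS$ has a two-sided dual $X^*$, obtained by reversing the word. Let $\cH_J\subset\cH$ and $\cS_J\subset\cS$ be the subcategories of objects supported on $P_J$. They are the corresponding categories for $L_J$.

\subsection{}\label{flag} An object has a {\it $\D$-flag} if it is an iterated extension of objects $\D_x$. We define $\N$-flags in the same way. By \ref{hecke} (a) and (c), $\D_x\Th_s$ is an extension of $\D_x$ and $\D_{xs}$ in some order. The analogous statements hold on the other side and for $\N$. So convolution with objects of $\cS$ preserves both kinds of flags.

For $x\in W$, let $\Th_x\in\cS$ be the object given by a chosen reduced word. There are maps $\D_x\to\Th_x\to\N_x$ which are isomorphisms over $BxB$. The cone of the first has a $\D$-flag and the fibre of the second has a $\N$-flag, in both cases with factors indexed by elements $<x$.

We say that $\Hom\bu(M,N)$ is {\it good of rank $n$} if it lives in degrees in $\Sigma$ and has a bimodule filtration with $n$ subquotients of the form $A_x$. This holds for some $n$ if $M$ has a $\D$-flag and $N$ has a $\N$-flag. Convolving $M$ and $N$ on the same side with $\D_x$ or $\N_x$ only twists the bimodule by an element of $W$, so it preserves goodness and rank.

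A graded contravariant cohomological functor $H$ on $\cH_J$ is called {\it even} if all $H(\D_x)$ live in degrees in $\Sigma$. Such a functor takes distinguished triangles of objects with $\D$-flags to short exact sequences. There is a similar statement for covariant functors and $\N$-flags.

\begin{lem}\label{comm}
Let $w\in W$ and $s\in I$ be such that $s'=w(s)\in I$. Then $\D_w\Th_s\cong\Th_{s'}\D_w$ and $\N_w\Th_s\cong\Th_{s'}\N_w$.
\end{lem}

\begin{proof}
Since $ws=s'w>w$, conjugation by $\D_w$ takes $\D_s$ to $\D_{s'}$. So it takes $\Th_s$ to an extension $X$ of $\one$ by $\D_{s'}$ with $\Hom(\one,X[1])=0$. The class of any such extension generates $\Hom(\one,\D_{s'}[1])$ over the local ring $\Hom(\one,\one)$. Two generators differ by a unit, so $X\cong\Th_{s'}$. For the second isomorphism, apply this to $w\i$.
\end{proof}

\begin{lem}\label{fact}
Let $H$ be even and let $X$ have a $\D$-flag with factors indexed by elements of $\Omega\subset W_J$. Then $H(X)$ is spanned by the elements $H(a)e$, where $x\in\Omega$, $a\in\Hom\bu(X,\Th_x)$ and $e\in H(\Th_x)$.
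\end{lem}

\begin{proof}
Choose a triangle $\D_x\to X\to X_1$ in which $X_1$ has a shorter flag. As $\Hom\bu(-,\Th_x)$ is even, the map $\D_x\to\Th_x$ extends to some $a:X\to\Th_x$. Let $e_0\in H(X)$. Its restriction to $\D_x$ extends to some $e\in H(\Th_x)$. Then $e_0-H(a)e$ comes from $H(X_1)$, and we conclude by induction.
\end{proof}

The following lemma will allow us to compare the actions of Frobenius in the two cases by looking only at $A$.

\begin{lem}\label{rigid}
Let $\psi(J)=J'\subset I$ and let $\phi$ be a nonzero scalar multiple of $\psi$, acting on $V$ and $A$. Let $\Phi:\cS_J\to\cS_{J'}$ be a monoidal equivalence which induces $\phi$ on $A$ and satisfies $\Phi(\Th_s)\cong\Th_{\psi(s)}$. Then $\Phi$ is monoidally isomorphic to the transport of bimodules along $\phi$.
\end{lem}

\begin{proof}
After composing with the inverse transport, we may assume that $\phi=\psi=1$. Extend $\Phi$ to direct sums and summands. Let $A^{(n)}$ be the $n$-th tensor power of $A$ over $A^{W_J}$. By \cite{S2}, $A^{(2)}$ is the indecomposable bimodule attached to $w_J$. It is the only indecomposable one that is not a summand of a product of fewer than $l(w_J)$ generators. Hence $\Phi(A^{(2)})\cong A^{(2)}$. Since $\Hom(A^{(2)},X)=X$ and $\Phi$ commutes with both actions of $A$, we get natural isomorphisms $X\cong\Phi(X)$. So we may assume that $\Phi$ is the identity functor, with some monoidal structure.

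Every object is a quotient of a sum of copies of $A^{(2)}$. Therefore this monoidal structure is multiplication by a unit $\gamma\in A^{(3)}$, and $\gamma_{123}\gamma_{134}=\gamma_{234}\gamma_{124}$ in $A^{(4)}$. The rings $A^{(n)}$ are complete local with residue field $E$. Write $\gamma=a\exp(\gamma')$, with $a\in E^\times$ and $\gamma'$ in the maximal ideal. Since $A$ is free over $A^{W_J}$, the additive Amitsur complex is exact. So $\gamma'=\beta_{12}+\beta_{23}-\beta_{13}$ for some $\beta\in A^{(2)}$, necessarily in the maximal ideal. The natural automorphism $a\exp(\beta)$ trivializes the monoidal structure.
\end{proof}

\section{Partial traces}

\subsection{}\label{pi} Fix a datum $d$. Let $Y=[U_J\backslash G/U_{J'}]$, on which $L_J$ acts by $\f$-conjugation. Then $\cZ=[Y/L_J]$. Let $\tilde\cZ=[Y/B_J]$. The map $p:\tilde\cZ\to\cZ$ is smooth and proper.

Let $\cY$ be the quotient of $[U\backslash G/U]$ by the $\f$-conjugation action of $T$. There are two $T$-torsors
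$$[U\backslash G/U]\to\cY\to[B\backslash G/B].$$
In case (e) we pull back along the second. In case (m) we take the $!$-direct image along the first and shift by $[r]$. In both cases we then pull back to $\tilde\cZ$, which is a bundle of affine spaces over $\cY$. This last step is fully faithful. Denote the resulting functor by $\pi$, and set $\ch=p_!\pi$.

For every $x\in W$, the operator $x\psi$ has finite order, so $1-c^{\pm1}x\psi$ is invertible on $V$. Thus on each Bruhat cell, the $\f$-conjugation action of $T$ differs from right translation by an isogeny. In case (m) the two actions therefore give the same monodromic complexes and the same completion. By \cite[appendix A]{BY}, $\pi$ is an exact functor to the ordinary category $D(\tilde\cZ)$, and it commutes with $!$- and $*$-extension from unions of cells. It takes $\D_w$ to the extension by zero of the constant sheaf on the cell, shifted by $[l(w)]$. (This functor is also used in \cite{E1, E2}.)

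\begin{lem}\label{torus}
If $\Hom\bu(M,N)$ is good of rank $n$, then the map $\Hom\bu(M,N)\to\Hom\bu(\pi M,\pi N)$ is surjective and its target has dimension $n$.
\end{lem}

\begin{proof}
Write the relevant $T$-torsor as a tower of $r$ torsors $f$ under $\mathbf G_m$. At each step there is a functorial triangle
$$N[-2]\to N\to f_*f^*N\ \text{ in case (e)},\qquad N\to N\to f^!f_!N\ \text{ in case (m)}.$$
The first map is a Chern class, respectively the logarithm of a monodromy operator. In case (m), the long exact sequences for the terms of a pro-object $N$ consist of finite-dimensional spaces, so they remain exact in the limit.

The $r$ operators so obtained act on $\Hom\bu(M,N)$ through the bimodule structure. By \ref{pi}, they act on each $A_x$ as multiplication by a basis of $V$. So they form a regular sequence on $\Hom\bu(M,N)$, with quotient of dimension $n$. The long exact sequences identify this quotient with $\Hom\bu(\pi M,\pi N)$.
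\end{proof}

\subsection{}\label{tau} Let $\cW=\tilde\cZ\times_\cZ\tilde\cZ$. It is the quotient of $L_J\times Y$ by the action $(b,b')\cdot(h,g)=(bh(b')\i,b'g\f(b)\i)$ of $B_J\times B_J$. The two projections are $p_1(h,g)=hg$ and $p_2(h,g)=g\f(h)$.

For $X\in\cH_J$ and $C\in\cH$ we define an object $\cK(X,C)$ on $\cW$. In case (e) it is $X\boxtimes C$. In case (m), $X\boxtimes C$ lives on a $T\times T$-torsor over $\cW$, and $\cK(X,C)$ is the pro-object obtained by $!$-direct image and the shift $[2r]$. Let $\Phi=\f_*:\cH_J\to\cH_{J'}$. Base change gives
$$p_{1!}\cK(X,C)=\pi(XC),\qquad p_{2!}\cK(X,C)=\pi(C\,\Phi X).$$
Since $pp_1=pp_2$, we obtain natural isomorphisms $\tau_{X,C}:\ch(XC)\to\ch(C\,\Phi X)$. They satisfy
\[\tag{a}\tau_{XX',C}=\tau_{X',C\Phi X}\circ\tau_{X,X'C},\qquad\tau_{\one,C}=1.\]
The first relation follows from the same construction on the triple fibre product. It shows that $\tau_{\one,C}$ is an idempotent automorphism, which gives the second.

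For $v\in W_J$, let $\cW_v\subset\cW$ be given by $h\in B_J\dot vB_J$, and let $p_{1,v},p_{2,v}$ be the restrictions of $p_1,p_2$. The objects $\cK(\D_v,C)$, $\cK(\Th_v,C)$, $\cK(\N_v,C)$ have a common restriction $\cK_v(C)$ to $\cW_v$. By the K\"unneth formula, the first is its $!$-extension and the third is its $*$-extension. Hence
\[\tag{b}p_{1,v*}\cK_v(C)=\pi(\N_vC),\qquad p_{2,v!}\cK_v(C)=\pi(C\D_{\psi(v)}).\]

\begin{lem}\label{radon}
Let $M,C\in\cH$. The adjunction map $\cK_v(C)\to p_{2,v}^!p_{2,v!}\cK_v(C)$ induces a bijection on $\Hom\bu(p_{1,v}^*\pi M,-)$.
\end{lem}

\begin{proof}
Monodromic complexes are iterated extensions of shifts of equivariant ones. So in case (m), the terms of $\cK_v(C)$ lie in the triangulated category generated by the objects $\cK_v(C')$ of case (e), and similarly for $\pi M$. It is therefore enough to treat case (e).

Taking $h=\dot v$, we write $\cW_v$ as a quotient of $G$. We must show that there are no maps, in any degree, from $p_{1,v}^*\pi M$ to the cone of the adjunction map. By descent we may forget equivariance and check this on $G$. There $p_{1,v}^*\pi M$ is a left translate of $M$, so it is right $U$-equivariant. The object $\cK_v(C)$ is $C$.

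Put $n=\f(\dot v)$. The functor $p_{2,v}^!p_{2,v!}$ is $!$-averaging for the action $a\cdot g=agn\f(a)\i n\i$ of $U\cap L_J$. Since $C$ is left $U$-equivariant and right $U_{J'}$-equivariant, its average is the $!$-average $C_1$ for right translation by $nUn\i$. The functor $C\mapsto C_1$ from $D(G/B)$ to $D(G/nBn\i)$ is convolution with $\D_{\psi(v)}$, up to a shift and translation by $n$. So it is an equivalence. Its right adjoint is $*$-averaging for right translation by $U$. Thus the cone of $C\to C_1$ is killed by this $*$-averaging, and receives no maps from right $U$-equivariant complexes.
\end{proof}

\subsection{}\label{tr} Let $z\in W$ satisfy $z\i(J)\subset I$. Let $\cM$ be the category of objects isomorphic to $\D_zM$ for some $M\in\cS$, with morphisms $\Hom\bu$. By Lemma \ref{comm}, it is stable under $\cS_J$ on the left. For $M,N\in\cM$ and $x,x'\in W_J$,
\[\tag{a}\Hom\bu(\D_xM\D_{\psi(x')},N)\cong\Hom\bu(M,\N_{x\i}N\N_{\psi(x')\i})\ \text{ is good.}\]
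Indeed, $\D_x\D_z\cong\D_z\D_{z\i xz}$. After cancelling $\D_z$ we are left with maps from $\D_{z\i xz}M_0$ to $N_0\N_{\psi(x')\i}$, where $M_0,N_0\in\cS$. The first object has a $\D$-flag and the second has a $\N$-flag.

Let $\Tr(\cM)$ be the $E$-linear category obtained from $\cM$ by adjoining morphisms $\tau_{X,C}:XC\to C\,\Phi X$, for $X\in\cS_J$ and $C\in\cM$, subject to naturality in $X$ and $C$ and to the relations \ref{tau} (a). Then $\ch$ extends to $\Tr(\cM)$.

\begin{prop}\label{ff}
For $M,N\in\cM$, the map
$$\Hom_{\Tr(\cM)}(M,N)\to\Hom\bu(\ch M,\ch N)$$
is bijective, and its target lives in degrees in $\Sigma$.
\end{prop}

\begin{rmk} The estimate in the first half of the proof is modelled on the cellular arguments of \cite{EL}. The filtration in the second half goes back to the orthogonality relations of \cite{DL}.
\end{rmk}

\begin{proof}
For $X_1,X_2\in\cH_J$, set $H(X_1,X_2)=\Hom\bu(X_1M\,\Phi X_2,N)$. By \ref{tr} (a), this functor is even in each variable when the other has a $\D$-flag. Let $n_v$ be the rank of $H_v=H(\D_{v\i},\D_v)$. We show that the source has dimension at most $\sum_{v\in W_J}n_v$, that the target has exactly this dimension, and that the map is onto.

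{\it Step 1.} For $X\in\cS_J$, let $\eta:\one\to XX^*$ and $\epsilon:X^*X\to\one$ be the duality maps. For $e\in H(X^*,X)$, put
$$[X,e]=e\circ\tau_{X,X^*M}\circ(\eta\,1_M).$$
Any $f:M\to XC$ can be written as $(1_Xf')\circ(\eta\,1_M)$. By naturality, every morphism $g\circ\tau_{X,C}\circ f$ therefore has the form $[X,e]$. Any $h:C\,\Phi X\to X'C'$ can be written as $(1_{X'C'}\,\Phi\epsilon)\circ(h'\,1_{\Phi X})$, with $h':C\to X'C'\,\Phi X^*$. By naturality and \ref{tau} (a), the composite $\tau_{X',C'}\circ h\circ\tau_{X,C}$ has the form $g\circ\tau_{XX',C'\Phi X^*}\circ f$. Hence the $[X,e]$ span the source. Naturality also gives
\[\tag{b}[X_1,H(1,a)e]=[X_2,H(a^*,1)e]\qquad\text{for }a:X_1\to X_2,\ e\in H(X_1^*,X_2).\]
By (b) and Lemma \ref{fact} for $H(X^*,-)$, the source is spanned by the $[\Th_v,e]$ with $v\in W_J$.

{\it Step 2.} Let $X=\Th_v$. We work modulo the span of all $[\Th_x,e']$ with $l(x)<l(v)$. Let $X'$ and $X''$ be the cones of $\D_v\to X$ and $\D_{v\i}\to X^*$. By evenness, $H(X^*,X)\to H_v$ is onto, and its kernel is the sum of the images of $H(X^*,X')$ and $H(X'',X)$. Apply Lemma \ref{fact} to $X'$, and also to $X''$ using the reversed reduced words. By (b), $[X,e]$ vanishes for $e$ in either image. So $[X,e]$ depends only on the image of $e$ in $H_v$.

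Now let $a$ in (b) be the right action of $\xi\in V$ on $X$. Then $a^*$ is the left action of $\xi$ on $X^*$, and we get $[X,\xi e]=[X,e\Phi(\xi)]$. Here $\Phi$ acts on $V$ by
\[\tag{c}c\i\psi\ \text{ in case (e)},\qquad c\psi\ \text{ in case (m)}.\]
Indeed, $\f_*$ acts on $H^2(BT)=V^*$ by the inverse transpose of $\f$, and on monodromy operators through the action of $\f$ on $X_*(T)$. By \ref{pi}, the quotient of $A_x$ by the elements $\xi e-e\Phi(\xi)$ is one-dimensional. So the $[X,e]$ contribute at most $n_v$ dimensions.

{\it Step 3.} By adjunction and base change,
$$\Hom\bu(\ch M,\ch N)=\Hom\bu(p_1^*\pi M,p_2^!\pi N).$$
List the elements $v_1,v_2,\dots$ of $W_J$ by non-increasing length. The union $\cW^i$ of $\cW_{v_1},\dots,\cW_{v_i}$ is open. Let $Q^i$ be the space $\Hom\bu(p_1^*\pi M,p_2^!\pi N)$ computed on $\cW^i$. For $v=v_i$ there is a long exact sequence with terms $Q_v\to Q^i\to Q^{i-1}$, where $Q_v=\Hom\bu(p_{1,v}^*\pi M,p_{2,v}^!\pi N)$.

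Put $N'=N\N_{\psi(v)\i}$ and fix an isomorphism $g_0:N'\D_{\psi(v)}\to N$. By \ref{tau} (b) and Lemma \ref{radon},
$$Q_v\cong\Hom\bu(p_{1,v}^*\pi M,\cK_v(N'))=\Hom\bu(\pi M,\pi(\N_vN')).$$
By Lemma \ref{torus} and \ref{tr} (a), this is a quotient of $\Hom\bu(M,\N_vN')$ of dimension $n_v$. In particular it lives in degrees in $\Sigma$. So the long exact sequences break into short ones, and the target has dimension $\sum n_v$.

{\it Step 4.} Let $v=v_i$ and $X=\Th_v$. It remains to show that the image in $Q^i$ of any $\theta\in Q_v$ comes from $\Tr(\cM)$. Surjectivity then follows by induction on $i$.

Maps $\bar f:M\to\N_vC$ and $\bar g:C\D_{\psi(v)}\to N$ give, by \ref{tau} (b) and adjunction, maps
$$p_{1,v}^*\pi M\to\cK_v(C)\to p_{2,v}^!\pi N.$$
Denote the composite by $\langle\bar g,\bar f\rangle\in Q_v$. Similarly, for $f:M\to XC$ and $g:C\,\Phi X\to N$, the image of $g\circ\tau_{X,C}\circ f$ is the composite $p_1^*\pi M\to\cK(X,C)\to p_2^!\pi N$. On $\cW^i$ the middle term is supported on $\cW_v$. So this composite restricts on $\cW^i$ to the image of $\langle\bar g,\bar f\rangle$, where $\bar f$ and $\bar g$ are induced by $f$ and $g$.

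By Step 3, $\theta=\langle g_0,f_0\rangle$ for some $f_0:M\to\N_vN'$. Take $C=N\,\Phi X^*\in\cM$, with its natural map $b:C\to N'$. By \ref{tr} (a) and \ref{flag}, $f_0$ lifts along $XC\to\N_vN'$ to some $f:M\to XC$. For the same reason, $g_0\circ(b\,1):C\D_{\psi(v)}\to N$ extends to some $g:C\,\Phi X\to N$. By the functoriality of $\cK_v$, we have $\langle\bar g,\bar f\rangle=\langle g_0,f_0\rangle=\theta$.
\end{proof}

For $\phi$ as in Lemma \ref{rigid}, let $\cT(J,\phi)$ be the category defined like $\Tr(\cS)$, with $\cS$ regarded as a category of bimodules and $\Phi$ the transport along $\phi$. This is a purely algebraic object.

\begin{cor}\label{two}
Each of the following categories is equivalent to $\cT(J,c\i\psi)$, compatibly with the indexing of objects by words:

(1) the objects $\ch(M)$ on $\cZ_d$ in case (e), for $M\in\cS$, with morphisms $\Hom\bu$;

(2) the objects $\ch(\D_uM)$ on $\cZ_{d^\vee}$ in case (m), for $M\in\cS$, with morphisms $\Hom$.

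There are no morphisms of nonzero degree between the objects in (2).
\end{cor}

\begin{proof}
For (1), use Proposition \ref{ff} with $z=1$, formula (c) in its proof, and Lemma \ref{rigid}.

For (2), use Proposition \ref{ff} for $d^\vee$ with $z=u$. By Lemma \ref{comm}, conjugation by $\D_u$ is a monoidal equivalence $\cS_J\to\cS_{u(J)}$. It acts on $A$ by $u$. So $M\mapsto\D_uM$ identifies $\Tr(\cM)$ with the category built from $\cS$ and $\cS_J$ using the functor $X\mapsto\f^\vee_*(\D_uX\D_u\i)$. This functor acts on $V$ by $(c\i\psi u\i)u=c\i\psi$. Now apply Lemma \ref{rigid}.
\end{proof}

\section{Restriction to the pieces}

\subsection{} Let $y\in{}^JW$ and $K=K(y)$. The pair $(K,\sigma_y)$ is a datum for the group $L_K$, and its stack is the classifying stack of $\Gamma_y$. Let $\ch_y$ be the corresponding functor from $\cH_K$ to complexes of representations of $\Gamma_y$. For $x\in W_K$, let
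$$X_x=\{hB_K\in L_K/B_K;\ h\i\sigma_y(h)\in B_K\dot xB_K\}.$$
These are the Deligne--Lusztig varieties of $\Gamma_y$. Put $R_x=\sum_i(-1)^iH^i_c(X_x)$. We have $\ch_y(\D_x)=R\Gamma_c(X_x)$ in case (e), and $\ch_y(\D_x)=R\Gamma_c(X_x)[l(x)]$ in case (m).

\begin{lem}\label{piece}
Let $X\in\cH_K$. In case (e),
$$\ch(X\D_y)\cong j_{y!}\ch_y(X),\qquad\ch(X\N_y)\cong j_{y*}\ch_y(X).$$
In case (m) the same holds with the right-hand sides shifted by $[l(y)]$.
\end{lem}

\begin{proof}
The objects $X\D_y$ and $X\N_y$ are the $!$- and $*$-extensions of the pullback of $X$ along $P_K\dot yB\to L_K$, shifted by $[l(y)]$ in case (m). The functor $\pi$ commutes with these operations. By Lemma \ref{orb}, the substack of $\tilde\cZ$ defined by $P_K\dot yB$ is proper over $\cZ_y$, with fibre $L_K/B_K$. On this fibre the map to $L_K$ is given by $h\mapsto h\i\sigma_y(h)$. Now apply $p_!=p_*$.
\end{proof}

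\begin{lem}\label{fin}
Let $\chi$ be an irreducible unipotent representation of $\Gamma_y$. In both cases, $\chi$ occurs in $\ch_y(X)$ for some $X\in\cS_K$. In case (e), the degrees in which it occurs, as $X$ runs over $\cS_K$, all have the same parity $\varepsilon(\chi)$. In case (m), it occurs only in degree $0$.
\end{lem}

\begin{proof}
By Proposition \ref{ff} for $L_K$, any two of these degrees are congruent modulo $\Sigma$. Take $x$ of minimal length such that $\chi$ occurs in $H^*_c(X_x)$. By \ref{flag}, $\ch_y(\Th_x)$ and $\ch_y(\D_x)$ have the same $\chi$-part. It suffices to show that $\chi$ occurs in $H_c^*(X_x)$ only in degree $l(x)$.

By minimality, the maps $H_c^*(X_x)\to IH^*(\overline{X_x})\to H^*(X_x)$ are bijective on $\chi$-parts. Every $L_K$-equivariant line bundle on $L_K/B_K$ is torsion on $X_x$, since $1-x\sigma_y$ is invertible on $V$. So an ample class acts by zero on the $\chi$-part of $IH^*(\overline{X_x})$. By the hard Lefschetz theorem, this part lies in the middle degree.
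\end{proof}

(For case (m), compare \cite{E2}.)

\subsection{} An exact functor $\mathsf t$ from $\cH$ to a triangulated category is called {\it cyclic} if $\mathsf t(\Th_sM)\cong\mathsf t(M\Th_{\psi(s)})$ for all $s\in J$ and $M\in\cH$. By \ref{tau}, $\ch$ is cyclic. The next result is a version of the reduction procedures of \cite{Be} and \cite{H}, in which we move the objects $\Th_s$ instead of the simple reflections.

\begin{prop}\label{list}
To each word $M\in\cS$ one can attach a finite list of pairs $(X,y)$, with $y\in{}^JW$ and $X\in\cS_{K(y)}$, depending only on the word, $J$ and $\psi$, such that:

(1) For every cyclic $\mathsf t$, the object $\mathsf t(M)$ is an iterated extension of the objects $\mathsf t(X\D_y)$, one for each entry. It is also an iterated extension of the objects $\mathsf t(X\N_y)$.

(2) If $M=X\Th_y$ with $X\in\cS_{K(y)}$, then the list consists of $(X,y)$ and of pairs $(X',y')$ with $l(y')<l(y)$.
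\end{prop}

\begin{proof}
Let $y\in{}^JW$ and $s\in I$. By \ref{not} (a) and Lemma \ref{comm}, one of the following holds:

(i) $ys\in{}^JW$, and $\D_y\Th_s$ is an extension of $\D_y$ and $\D_{ys}$;

(ii) $y(s)\in J$, and $\D_y\Th_s\cong\Th_{y(s)}\D_y$.

Start from $\D_1M$ and apply this to the letters of $M$ in turn. This expresses $M$ as an iterated extension of objects $\Th_{s_1}\cdots\Th_{s_m}\D_y$ with $s_i\in J$ and $y\in{}^JW$.

If all $s_i$ lie in $K(y)$, we put this pair in the list. Otherwise we use cyclicity to pass to $\Th_{s_2}\cdots\Th_{s_m}\D_y\Th_{\psi(s_1)}$. In case (i) we get two objects of the same kind with $m-1$ letters. In case (ii), $y$ is unchanged and the word becomes $(s_2,\dots,s_m,y\psi(s_1))$. If (ii) occurred indefinitely, the roots $(y\psi)^n(s_i)$ would form a subset of $J$ stable under $y\psi$, and all $s_i$ would lie in $K(y)$. So the process stops. It runs in the same way for $\N$. This proves (1).

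For $M=X\Th_y$, the process does produce $(X,y)$. Take $\mathsf t=\ch$ in case (e). By Lemma \ref{piece} and the parity statement in Lemma \ref{fin}, $j_{y'}^*\ch(M)$ is, up to even shifts, the direct sum of the $\ch_{y'}(X')$ over the entries $(X',y')$. Each summand is nonzero, being the cohomology of a nonempty variety. On the other hand, $M$ is supported on the closure of $P_K\dot yB$ and agrees with $X\D_y$ on $P_K\dot yB$. By Lemma \ref{orb} (3), $j_y^*\ch(M)=\ch_y(X)$, and $j_{y'}^*\ch(M)=0$ for all other $y'$ with $l(y')\ge l(y)$. This proves (2).
\end{proof}

For $\la=(y,\chi)$, set $|\la|=l(y)+\varepsilon(\chi)\in\mathbf Z/2$.

\begin{cor}\label{par}
(1) In case (e), each $\ch(M)$ with $M\in\cS$ is a direct sum of shifts of objects $\IC(\la)$ with $\la\in\Lambda_d$, and every $\la$ occurs for some $M$.

(2) The $*$- and $!$-restrictions of $\IC(\la)$ to the pieces involve only unipotent local systems. Both $\Hom(\IC(\la),\N(\mu)[i])$ and $\Hom(\D(\mu),\IC(\la)[i])$ vanish unless $i\equiv|\la|+|\mu|$.

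(3) The objects $\D(\la)$ and $\N(\la)$ belong to $\Perv_d$.
\end{cor}

\begin{proof}
By the decomposition theorem, $\ch(M)$ is a semisimple complex in case (e). By Proposition \ref{list} and Lemmas \ref{piece} and \ref{fin}, its $*$- and $!$-restrictions involve only unipotent $\chi$, each in degrees of parity $\varepsilon(\chi)$. If $\chi$ occurs in $\ch_y(X)$, then a shift of $\IC(y,\chi)$ is a summand of $\ch(X\Th_y)$. This proves (1) and (2).

For (3) we use case (m). The same results show that the $*$- and $!$-restrictions of $\mathcal F=\ch(X\Th_y)$ to all pieces lie in perverse degree $0$. So $\mathcal F$ is perverse. In the triangle $j_{y!}j_y^*\mathcal F\to\mathcal F\to\mathcal F'$, the third term is an iterated extension of objects $\D(y',\chi')$ with $l(y')<l(y)$. By induction it is perverse. So the first term lies in perverse degrees $\ge0$. Since $j_{y!}$ is right $t$-exact, it is perverse. For suitable $X$ it has $\D(y,\chi)$ as a summand. The argument for $\N(y,\chi)$ is dual.

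Suppose that $\D(\la)$ had composition factors outside $\Perv_d$. Choose one whose piece $\cZ_{y'}$ has maximal dimension. By (2), the class of $j_{y'}^*\D(\la)$ in the Grothendieck group would involve a non-unipotent local system, which is absurd. For $\N(\la)$ use $j_{y'}^!$.
\end{proof}

\section{Koszul duality}

\subsection{} A positively graded algebra $\fE$ with semisimple degree zero part $\fE^0$ is {\it Koszul} if $\Ext^i_\fE(\fE^0,\fE^0)$ is pure of internal degree $i$ for every $i$. Its Yoneda algebra is then its {\it Koszul dual}; see \cite[section 2]{BGS}. Set
$$\fE_d=\bigoplus_{\la,\mu\in\Lambda_d}\Hom\bu(\IC(\la),\IC(\mu)).$$

\begin{thm}\label{main}
Let $d$ and $d^\vee$ be dual data.

(1) $\Perv_d$ is a highest weight category for the closure order on the pieces, with standard objects $\D(\la)$ and costandard objects $\N(\la)$. Its Ext groups agree with those computed in $D(\cZ_d)$.

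(2) Let $Q(\la)$ be the projective cover of $\IC(\la)$. There are a bijection $\Lambda_d\to\Lambda_{d^\vee}$ of the form $\la=(y,\chi)\mapsto\la^\vee=(uy,\chi^\vee)$ and isomorphisms
$$\Ext\bu(\IC(\la),\IC(\mu))\cong\Hom(Q(\la^\vee),Q(\mu^\vee))$$
compatible with composition. Thus $\Perv_{d^\vee}$ is equivalent to the category of finite-dimensional right $\fE_d$-modules.

(3) For $x\in W_{K(y)}$ we have $\langle\chi^\vee,R_{uxu\i}\rangle=(-1)^{\varepsilon(\chi)+l(x)}\langle\chi,R_x\rangle$. In particular, trivial and Steinberg representations are exchanged.

(4) The algebra $\fE_d$ is Koszul, and its Koszul dual is $\fE_{d^\vee}$.
\end{thm}

\begin{rmk}
The formula in (3) is the one satisfied by Alvis--Curtis duality. By \ref{ex}, the theorem applies with Lusztig's stratification on either side and the stack of $G$-zips on the other.
\end{rmk}

\begin{proof}
(1) Since duality is symmetric, we may prove this for $d^\vee$. In case (m), put $\mathsf t(M)=\ch(\D_uM)\in D(\cZ_{d^\vee})$. By Lemma \ref{comm}, $\mathsf t$ is cyclic with respect to $J$ and $\psi$. For $X\in\cS_J$, let ${}^uX\in\cS_{u(J)}$ be obtained by applying $u$ to each letter. For $y\in{}^JW$ we have $l(uy)=l(u)-l(y)$, so $\D_u\N_y\cong\D_{uy}$. Hence for $X\in\cS_{K(y)}$,
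\[\tag{a}\mathsf t(X\N_y)\cong\ch({}^uX\D_{uy})\cong j_{uy!}\ch_{uy}({}^uX)[l(uy)].\]
By Lemma \ref{fin}, this is a direct sum of objects $\D(uy,\chi')$, and each of these occurs for some $X$. By Proposition \ref{list} (1), every $\mathsf t(M)$ with $M\in\cS$ is an iterated extension of standard objects. By Corollary \ref{par} (3), it lies in $\Perv_{d^\vee}$.

By \ref{hecke} (c), $\N_s$ is an extension of $\Th_s$ and $\one[1]$. So $X\N_y$ is an iterated extension of objects $N[n]$ with $N\in\cS$ and $n\ge0$. By (a) and the last assertion of Corollary \ref{two},
$$\Hom(\mathsf t(M),\D(\nu)[i])=0\qquad\text{for } i>0,\ \nu\in\Lambda_{d^\vee}.$$
By Corollary \ref{par} (2), each $\mathcal F\in\Perv_{d^\vee}$ is an iterated extension of objects $\D(\nu)[n]$ with $n\ge0$. So $\Hom(\mathsf t(M),\mathcal F[i])=0$ for $i\ne0$, and $\mathsf t(M)$ is projective.

We have also seen that every $\D(\nu)$ lies in the thick subcategory generated by the $\mathsf t(M)$. Hence every simple object receives a nonzero map from some $\mathsf t(M)$. So there are enough projectives, each indecomposable one is a summand of some $\mathsf t(M)$, and the Ext groups agree with those of $D(\cZ_{d^\vee})$.

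The $*$-restrictions of the summand $Q(\nu)$ lie in perverse degree $0$. So the filtration by open unions of pieces gives a filtration of $Q(\nu)$ by standard objects. In it, $\D(\nu')$ occurs
$$\dim\Hom(Q(\nu),\N(\nu'))=[\N(\nu'):\IC(\nu)]$$
times. Thus $\D(\nu)$ occurs once, at the top, and all other factors belong to strictly larger pieces. This proves (1).

(2) Adjoin direct sums and summands to the two categories in Corollary \ref{two}. By Corollary \ref{par} (1), the indecomposable objects of the first are the $\IC(\la)$, $\la\in\Lambda_d$. By the above, those of the second are the $Q(\nu)$, $\nu\in\Lambda_{d^\vee}$. This gives a bijection $\la\mapsto\la^\vee$ and the required isomorphisms.

It remains to locate $\la^\vee$. Let $M=X\Th_y$ with $X\in\cS_{K(y)}$. By Proposition \ref{list} (2), the multiplicity of $\IC(y,\chi)$ in $\ch(M)$, counted over all shifts, is the total multiplicity of $\chi$ in $\ch_y(X)$. All other summands belong to elements $y'$ with $l(y')<l(y)$. By the same proposition, (a), and the standard filtrations of the $Q(\nu)$, the multiplicity of $Q(uy,\chi')$ in $\mathsf t(M)$ is that of $\chi'$ in $\ch_{uy}({}^uX)$. All other summands belong to elements $uy'$ with $l(y')<l(y)$.

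Suppose that $(y_1,\chi)^\vee=(uy_2,\chi')$. Taking $y=y_1$ and a suitable $X$, we see that $y_2=y_1$ or $l(y_2)<l(y_1)$. Taking $y=y_2$, we see that $y_1=y_2$ or $l(y_1)<l(y_2)$. So $y_1=y_2$.

(3) Let $X=\Th_{s_1}\cdots\Th_{s_m}\in\cS_{K(y)}$, and write $(1+s_1)\cdots(1+s_m)=\sum m_xx$ in the group ring of $W_{K(y)}$. Then $X$ has a $\D$-flag in which $\D_x$ occurs $m_x$ times. By Lemma \ref{fin}, the two multiplicities in the proof of (2) can be read off from Euler characteristics. Their equality says that
$$(-1)^{\varepsilon(\chi)}\sum_xm_x\langle\chi,R_x\rangle=\sum_x(-1)^{l(x)}m_x\langle\chi^\vee,R_{uxu\i}\rangle.$$
Such products span the group ring, so the formula follows. The trivial and Steinberg characters are the averages of $R_x$ and of $(-1)^{l(x)}R_x$ respectively. This gives the last assertion.

(4) By (1) and (2), the Yoneda algebra of $\fE_d$ is $\fE_{d^\vee}$, and vice versa. Let $g_d=\dim(\rad\fE_d/\rad^2\fE_d)$. This is the dimension of the degree one part of the Yoneda algebra. Hence
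$$\dim\fE_d^1\le g_d=\dim\fE_{d^\vee}^1\le g_{d^\vee}=\dim\fE_d^1.$$
So equality holds, and both algebras are generated in degrees $0$ and $1$. For $\fE_d$, this means that $\Ext^1_{\fE_d}(\fE_d^0,\fE_d^0)$ is pure of internal degree $1$. For $\fE_{d^\vee}$, it means that $\Ext^i_{\fE_d}(\fE_d^0,\fE_d^0)$ is spanned by products of $i$ classes in $\Ext^1$. So it is pure of internal degree $i$.
\end{proof}

\begin{cor}\label{inv}
Let $\la,\mu\in\Lambda_d$. Then

(1) $\sum_{\nu\in\Lambda_d}p_{\la,\nu}(t)\,p_{\mu^\vee,\nu^\vee}(-t)=\delta_{\la,\mu}$.

(2) $\sum_i\big[\rad^i\D(\mu^\vee)/\rad^{i+1}\D(\mu^\vee):\IC(\la^\vee)\big]\,t^i=p_{\mu,\la}(t)$.
\end{cor}

\begin{proof}
Order $\Lambda_d$ by increasing $l(y)$. Let $\mathsf P=(p_{\mu,\la})$. Let $\mathsf P'_{\mu,\la}$ and $\mathsf H_{\la,\mu}$ be the Poincar\'e polynomials of $\Hom\bu(\D(\mu),\IC(\la))$ and of $\Hom\bu(\IC(\la),\IC(\mu))$. The matrices $\mathsf P$ and $\mathsf P'$ are upper unitriangular. The filtration by pieces computes $\Hom\bu(\IC(\la),\IC(\mu))$ from the spaces $\Hom\bu(j_y^*\IC(\la),j_y^!\IC(\mu))$. By Corollary \ref{par} (2), these all have the same parity. So $\mathsf H=\mathsf P^T\mathsf P'$.

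Let $\mathsf P_\vee$, $\mathsf P'_\vee$, $\mathsf H_\vee$ be the same matrices for $d^\vee$, evaluated at $-t$ and indexed by $\Lambda_d$ through $\la\mapsto\la^\vee$. The first two are lower unitriangular.

(1) By Theorem \ref{main} (4), the $i$-th term of the minimal graded projective resolution of a simple $\fE_d$-module is generated in degree $i$. Taking graded dimensions gives $\mathsf H\mathsf H_\vee^T=1$. Thus
$$\mathsf P'(\mathsf P'_\vee)^T=(\mathsf P_\vee\mathsf P^T)\i.$$
The left side is upper unitriangular and the right side is lower unitriangular. So $\mathsf P_\vee\mathsf P^T=1$.

(2) Regard the $Q(\la^\vee)$ as graded $\fE_d$-modules generated in degree $0$. The standard objects and the standard filtrations of projectives are defined by sums of images of maps between projectives, so they inherit gradings. Hence $\mathsf H=\mathsf D^T\mathsf D'$, where $\mathsf D_{\mu,\la}$ is the graded multiplicity of $\IC(\la^\vee)$ in $\D(\mu^\vee)$, and $\mathsf D'_{\mu,\la}$ is that of $\D(\mu^\vee)$ in $Q(\la^\vee)$. Both matrices are upper unitriangular. Such a factorization is unique, so $\mathsf D=\mathsf P$. Since $\fE_d$ is generated in degrees $0$ and $1$, the grading filtration of $\D(\mu^\vee)$ is its radical filtration.
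\end{proof}

\subsection{} Let $S$ be the special fibre of a Shimura variety of Hodge type, with hyperspecial level at an odd prime. By \cite{Zha}, there is a smooth morphism from $S$ to a stack of $G$-zips whose fibres are the Ekedahl--Oort strata. Smooth pullback preserves intersection complexes up to shift. So Corollary \ref{inv} (1) expresses the local intersection cohomology of every closed Ekedahl--Oort stratum in terms of that of the varieties $\overline{\cP_{J,y}}$. For the moduli space of principally polarized abelian varieties, $\cP_J$ is the Lagrangian Grassmannian. For $J=\emptyset$ the corollary is the inversion formula of \cite{KL}.

\subsection{} We end with an example. Let $G=GL_n$ be split and $\cP_J=\mathbf P^{n-1}$. The stratum of dimension $i$ consists of the points whose rational span is a $\mathbf P^i$. Its group is $\FF_{q^{i+1}}^\times\times GL_{n-1-i}(\FF_q)$. So $\Lambda_d$ is the set of partitions of size less than $n$, and by Theorem \ref{main} (3) the map $\la\mapsto\la^\vee$ is transposition.

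The normalization of a closed stratum is a disjoint union of projective spaces, and unipotent local systems are constant on each component. By Pieri's rule, $p_{\mu,\la}=t^k$ if $\mu/\la$ is a horizontal strip of size $k$, and $p_{\mu,\la}=0$ otherwise. Thus $\mathsf P$ is the matrix of multiplication by $\sum h_kt^k$ on Schur functions, and its inverse is multiplication by $\sum e_k(-t)^k$.

On the dual side, the pieces classify the $p$-kernels of one-dimensional formal modules with \'etale part, of total height $n$, by their \'etale height. Corollary \ref{inv} (2) says that the $k$-th radical layer of the standard object attached to a partition is the sum of the simple objects obtained by removing a vertical strip of size $k$.

\begin{thebibliography}{PWZ2}

\bibitem[A]{A} F. Andreatta, {\it On two mod $p$ period maps: Ekedahl--Oort and fine Deligne--Lusztig stratifications}, arXiv:2103.12361.

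\bibitem[Be]{Be} R. B\'edard, {\it On the Brauer liftings for modular representations}, J. Algebra 93 (1985).

\bibitem[BGS]{BGS} A. Beilinson, V. Ginzburg and W. Soergel, {\it Koszul duality patterns in representation theory}, J. Amer. Math. Soc. 9 (1996).

\bibitem[BN]{BN} D. Ben-Zvi and D. Nadler, {\it The character theory of a complex group}, arXiv:0904.1247.

\bibitem[BY]{BY} R. Bezrukavnikov and Z. Yun, {\it On Koszul duality for Kac--Moody groups}, Represent. Theory 17 (2013).

\bibitem[DL]{DL} P. Deligne and G. Lusztig, {\it Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem[EL]{EL} B. Elias and A. Lauda, {\it Trace decategorification of the Hecke category}, J. Algebra 449 (2016).

\bibitem[E1]{E1} A. Eteve, {\it Free monodromic Hecke categories and their categorical traces}, arXiv:2412.13323.

\bibitem[E2]{E2} A. Eteve, {\it Tilting representations of finite groups of Lie type}, arXiv:2412.13326.

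\bibitem[GRV]{GRV} D. Gaitsgory, N. Rozenblyum and Y. Varshavsky, {\it Applications of (higher) categorical trace II: Deligne--Lusztig theory}, arXiv:2603.26957.

\bibitem[H]{H} X. He, {\it $G$-stable pieces and partial flag varieties}, Contemp. Math. 478 (2009).

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, {\it Representations of Coxeter groups and Hecke algebras}, Invent. Math. 53 (1979).

\bibitem[La]{La} C. Lang, {\it Perverse sheaves on the stack of $G$-zips}, arXiv:2505.10362.

\bibitem[LNY]{LNY} P. Li, D. Nadler and Z. Yun, {\it Functions on the commuting stack via Langlands duality}, Ann. of Math. 200 (2024).

\bibitem[L1]{L1} G. Lusztig, {\it A class of perverse sheaves on a partial flag manifold}, Represent. Theory 11 (2007).

\bibitem[L2]{L2} G. Lusztig, {\it Unipotent representations as a categorical centre}, Represent. Theory 19 (2015).

\bibitem[PWZ1]{PWZ1} R. Pink, T. Wedhorn and P. Ziegler, {\it Algebraic zip data}, Doc. Math. 16 (2011).

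\bibitem[PWZ2]{PWZ2} R. Pink, T. Wedhorn and P. Ziegler, {\it $F$-zips with additional structure}, Pacific J. Math. 274 (2015).

\bibitem[S1]{S1} W. Soergel, {\it Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. 3 (1990).

\bibitem[S2]{S2} W. Soergel, {\it The combinatorics of Harish-Chandra bimodules}, J. Reine Angew. Math. 429 (1992).

\bibitem[Zha]{Zha} C. Zhang, {\it Ekedahl--Oort strata for good reductions of Shimura varieties of Hodge type}, Canad. J. Math. 70 (2018).

\bibitem[Zhu]{Zhu} X. Zhu, {\it Tame categorical local Langlands correspondence}, arXiv:2504.07482.

\end{thebibliography}

\end{document}
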